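# Algebraizing topological vector bundles beyond dimension four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asok, Fasel and Hopkins characterized the algebraizable rank two topological bundles on smooth complex affine fourfolds. We give necessary and sufficient conditions for algebraizability in every rank in dimensions five and six, and in every rank $r\ge d-3$ in arbitrary dimension $d$. On fivefolds a new obstruction appears in $CH^4/6$, and both of its primary parts can be nonzero. The main tool is a corank two analogue of Murthy's splitting conjecture: for $d\ge5$, a bundle of rank $d-2$ on a smooth complex affine $d$-fold has a nowhere vanishing section if and only if its Chow–Witt Euler class vanishes.

## 1. Introduction

Throughout, $X$ is a connected smooth affine complex variety of dimension $d$. A complex topological vector bundle on $X(\mathbb C)$ is *algebraizable* if it is isomorphic to $V^{an}$ for an algebraic bundle $V$.

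### Known results

For $d\le3$, every bundle with algebraic Chern classes is algebraizable [MS, MKM]. For $d=4$, Asok, Fasel and Hopkins [AFH] proved that a rank two bundle is algebraizable if and only if its Chern classes lift to Chow classes satisfying
$$Sq^2c_2+c_1c_2=0\quad\text{in }CH^3(X)/2 .$$
They also showed that this condition can fail. Brazelton, Opie and Syed [BOS] studied the fibres of the Chern class map on fourfolds. In higher dimensions there are results for special varieties; see the survey [ABH2]. I know of no previous criterion in rank two valid for all $X$ of a given dimension $d\ge5$.

There is a related splitting problem. A bundle of rank $d$ (Murthy [Mu]) or $d-1$ (Asok–Bachmann–Hopkins [ABH]) has a nowhere vanishing section if and only if its top Chern class vanishes. In rank $d-2$, vanishing of the Euler class was known to suffice under extra hypotheses. See [BOS] for $d=4$ with $CH^3(X)/2=0$, and Liu–Yang [LY], who impose conditions on the secondary obstruction group.

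### New results

For a line bundle $L$, let $KSp(X,L)$ be the Grothendieck group of bundles with a nondegenerate alternating $L$-valued form. If $d\le6$, each rank two class $\xi\in KSp(X,L)$ is represented topologically by a unique rank two bundle $\rho(\xi)$.

If $d=5$, each element $z$ of the Chow–Witt group $\widetilde{CH}{}^2(X,L)$ is the leading term of such a class $\xi$. We show in §5 that
$$\rho_L(z):=\rho(\xi),\qquad \Phi_L(z):=c_4(\xi)\in CH^4(X)/6$$
depend only on $z$.

**Theorem A.** *Let $d=5$.*

1. *A rank two topological bundle is algebraizable if and only if it is isomorphic to $\rho_L(z)$ for some $L$ and $z$ with $\Phi_L(z)=0$.*
2. *Classes $c_1=c_1(L)$ and $c_2\in CH^2(X)$ are the Chern classes of an algebraic rank two bundle if and only if $c_2$ lifts to some $z\in\widetilde{CH}{}^2(X,L)$ with $\Phi_L(z)=0$.*
3. *If $z$ lifts $c_2$, then $\Phi_L(z)\equiv P^1c_2-c_1^2c_2-c_2^2\pmod 3$.*

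**Theorem B.** *Let $d=6$. A rank two topological bundle is algebraizable if and only if it is isomorphic to $\rho(\xi)$ for some $L$ and some rank two class $\xi\in KSp(X,L)$ whose Borel class $\tilde b_2(\xi)\in\widetilde{CH}{}^4(X)$ vanishes.*

A *lift* of a topological bundle $E$ is a class $\xi\in K_0(X)$ mapping to $[E]$. For odd $n$, the Chern class $c_n(\xi)$ has a refinement $\tilde c_n(\xi)\in\widetilde{CH}{}^n(X,\det\xi)$, defined in §4.

**Theorem C.** *A topological bundle of rank $r$ is algebraizable if and only if it has a lift $\xi$ satisfying the following condition.*

| | Range | Condition |
|---|---|---|
| (a) | $r\ge d-1$ | none |
| (b) | $r=d-2$, $d\ge4$ | $c_{d-1}(\xi)\in(d-2)!\,CH^{d-1}(X)$ |
| (c) | $r=d-3$, $d\ge7$ odd | $c_{d-1}(\xi)\in(d-2)!\,CH^{d-1}(X)$ and $\tilde c_{d-2}(\xi)=0$ |
| (d) | $r=d-3$, $d\ge6$ even | $c_{d-1}(\xi)=c_d(\xi)=0$, and $c_{d-2}(\xi)=0$ in algebraic cobordism |

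Cases (a) and (b) follow quickly from [Mu] and [ABH]. For $d=4$, case (b) is the criterion of [AFH], since $c_3\equiv Sq^2c_2+c_1c_2\pmod2$. Cases (c) and (d), like Theorems A and B, rest on the next theorem.

**Theorem D.** *Let $d\ge5$. An algebraic bundle $V$ of rank $d-2$ on $X$ has a nowhere vanishing section if and only if its Euler class $e(V)\in\widetilde{CH}{}^{d-2}(X,\det V)$ is zero.*

Finally, we show that the obstructions occur, and we answer [AFH, Question 1] for every rank and dimension.

**Theorem E.**

1. *There is a hypersurface complement $X\subset\mathbb P^5$, with hyperplane class $h$, carrying rank two topological bundles $E_b$ for $b\in\mathbb Z$, with $c_1=0$ and $c_2=bh^2$, such that $E_b$ is algebraizable if and only if $12\mid b(b+1)$. The obstruction of [AFH] vanishes for every $b$.*
2. *For every $d\ge4$, some $X$ of dimension $d$ carries a non-algebraizable bundle $E$ of rank $d-2$ such that $E\oplus\mathbb C$ is algebraizable.*
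3. *Algebraicity of Chern classes implies algebraizability for all rank $r$ bundles on all $X$ of dimension $d$ if and only if $r=1$ or $d\le\min(5,r+1)$.*

We obtain no criterion for $2\le r\le d-4$ when $d\ge7$.

## 2. Quoted results

### Classical facts

The space $X(\mathbb C)$ has the homotopy type of a finite complex of dimension at most $d$. Hence bundles of rank $r\ge d/2$ on it are determined by their K-classes. Also, the step $F^jK_0(X)$ of the codimension filtration maps to zero in topological K-theory when $2j>d$.

On $F^jK_0(X)$ the classes $c_1,\dots,c_{j-1}$ vanish, and $c_j$ has image $(j-1)!\,CH^j(X)$ [Fu, §15.3]. For $d>0$, the group $CH^d(X)$ is divisible. Combining these facts with the splitting theorems of Serre, [Mu] and [ABH] gives the following.

**Lemma 2.1.** *Let $d\ge4$, and let $\xi\in K_0(X)$ satisfy $c_{d-1}(\xi)\in(d-2)!\,CH^{d-1}(X)$. Then there is $\zeta\in F^{d-1}K_0(X)$ such that $\xi+\zeta$ is, up to trivial summands, the class of a bundle of rank $d-2$. If $c_{d-1}(\xi)=c_d(\xi)=0$, we may take $\zeta=0$.*

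We use Nisnevich cohomology of Morel's sheaves $\mathbf K^{MW}_n(L)$, $\mathbf I^n(L)$ and $\mathbf K^M_n$ [Mo]. Twists matter only modulo squares, and $\langle-1\rangle=1$ over $\mathbb C$. The coniveau spectral sequence gives
$$H^{2n-1,n}(-,\mathbb Z)=H^{n-1}(-,\mathbf K^M_n),$$
and likewise modulo 2.

Let $Z\subset X$ be closed of codimension at least $j$. Let $J\to X\setminus Z$ be a *Jouanolou torsor*, that is, a vector bundle torsor with affine total space. Purity and homotopy invariance show that
$$H^i(X,\mathbf K^{MW}_n(L))\to H^i(J,\mathbf K^{MW}_n(L))\ \text{ is injective for }i<j\text{ and bijective for }i<j-1.\tag{2.1}$$

### Motivic facts

Write $\mathbf 1\in SH(\mathbb C)$ for the sphere spectrum, $f_q$ and $s_q$ for effective covers and slices, and $\mathrm{Re}$ for Betti realization. Put $Q=\Omega^\infty\Sigma^\infty$, with stabilization taken with respect to $\mathbb P^1$. A spectrum is *torsion* if its rationalization is zero.

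**(M1)** The sphere is connective, with zeroth homotopy module $\mathbf K^{MW}_*$ [Mo]. We have $s_0\mathbf 1=H\mathbb Z$ and $s_1\mathbf 1=\Sigma^{1,1}H\mathbb Z/2$ (Voevodsky, Levine; see [RSØ]). Moreover $\mathbf 1_{\mathbb Q}=H\mathbb Q$ [CD, §16.2], so $f_q\mathbf 1$ is torsion for $q\ge1$.

**(M2)** (Levine [Le].) If $A$ is effective and torsion, then $[\Sigma^i\mathbf 1,A]\to\pi_i\mathrm{Re}\,A$ is bijective for all $i$. The spectrum $\mathrm{Re}\,f_q\mathbf 1$ is $(q-1)$-connected.

**(M3)** [ABH] Let $O(S^{p,q})$ be the class of pointed motivic spaces generated by the spaces $S^{p,q}\wedge U_+$, with $U$ smooth, under colimits and cofibre extensions. Its members are $(p-q-1)$-connected. If $F\in O(S^{p,q})$ with $p-q\ge2$ and $q\ge2$, then
$$\operatorname{fib}(F\to QF)\in O(S^{a,2q}),\qquad a=\min(2p-1,\ p+2q-1).$$

Theorem 1 of [ABH] states this for $F\to\Omega^{2,1}\Sigma^{2,1}F$. To pass to $Q$, apply it to every $\Sigma^{2i,i}F$ and use the cellular calculus of that paper. The classes are closed under colimits and fibre extensions, and $\Omega^{2i,i}$ carries $O(S^{a+4i,2q+2i})$ into $O(S^{a+2i,2q+i})\subset O(S^{a,2q})$.

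**(M4)** [AFH2] For $r\ge3$, the map $\mathbb A^r\setminus0\to K(\mathbb Z(r),2r-1)$ is a rational isomorphism on homotopy sheaves.

**(M5)** [AHW] The set $[X,BGL_r]_{\mathbb A^1}$ classifies rank $r$ bundles on $X$. If $V=V'\oplus\mathcal O$, every motivic homotopy class of sections of $GL(V)/GL(V')\to X$ contains an actual section. The latter is Theorem 2.4.2 of part II, applied over the base $X$; its homotopy invariance hypothesis holds by Lindel's theorem.

## 3. Nowhere vanishing sections

The guiding principle is that torsion phenomena in weights at least $d$ are topological. For motivic cohomology this goes back to Suslin.

For a bundle $V$ on a smooth variety $U$, let $U^{-V}\in SH(\mathbb C)$ be the Thom spectrum of $-V$.

**Lemma 3.1.** *Let $\dim U=d$ and $\operatorname{rk}V=r\ge0$. If $A$ is torsion and $(d-r)$-effective, then for all $i$ realization gives a bijection*
$$[\Sigma^iU^{-V},A]\cong[\Sigma^iU(\mathbb C)^{-V},\mathrm{Re}\,A].$$

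*Proof.* Choose a normal crossings compactification. By homotopy purity, $\Sigma^\infty U_+$ lies in the thick subcategory generated by Thom spectra $Y^N$, with $Y$ smooth and proper and $\dim Y+\operatorname{rk}N=d$. The dual of $Y^N$ is $Y^{-N-TY}$, which is $(-d)$-effective.

Mayer–Vietoris for a cover trivializing $V$ now shows that $U^{-V}$ is dualizable, with $(r-d)$-effective dual. Apply (M2) to the smash product of this dual with $A$. ∎

**Lemma 3.2.** *Let $F\in O(S^{p,q})$ have torsion homotopy sheaves, where $p-q\ge2$ and $q\ge\max(d,2)$. Let $\mathcal P$ be a Nisnevich sheaf of spaces on étale $X$-schemes which is Nisnevich locally equivalent to the restriction of $F$. Then $\mathcal P(X)\ne\emptyset$.*

*Proof.* Put $F_0=F$ and $F_{j+1}=\operatorname{fib}(F_j\to QF_j)$. By (M3), $F_j\in O(S^{p_j,q_j})$, where $q_j=2^jq$ and $p_j-q_j$ is strictly increasing.

A simply connected motivic space with torsion homotopy sheaves has rationally acyclic stalks, so its suspension spectrum is torsion. By induction, every $F_j$ has torsion homotopy sheaves. The spectrum $\Sigma^\infty F_j$ is torsion and $q_j$-effective. Its realization $A_j$ is torsion and $(p_j-1)$-connected.

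Restrict all presheaves to étale $X$-schemes, and let $a$ denote étale hypersheafification. By Lemma 3.1, $QF_j$ is the presheaf
$$U\mapsto\operatorname{Map}(U(\mathbb C),\Omega^\infty A_j).$$
This is an étale hypersheaf [DI]. By Artin's comparison theorem, its étale homotopy sheaves are the constant sheaves $\pi_iA_j$. The $F_j$ become arbitrarily highly connected, so the long exact sequences show that the étale homotopy sheaves of $F_j$ vanish below degree $p_j$. They are also torsion.

An affine $U$ étale over $X$ has étale cohomological dimension at most $d$ for torsion sheaves. Obstruction theory in the Postnikov tower, which converges by this bound, gives:

> $(*)$ If an étale hypersheaf $\mathcal G$ is locally $(m-1)$-connected with torsion homotopy sheaves, and $m\ge d+2$, then $\mathcal G(U)$ is nonempty and $(m-d-1)$-connected for every such $U$.

Since $a$ is left exact and fixes $QF_j$, the fibre of $F_j\to aF_j$ is independent of $j$. By $(*)$, the Nisnevich stalks of both $F_j$ and $aF_j$ are $(p_j-q_j-1)$-connected. Letting $j\to\infty$ shows that the fibre has contractible stalks. As the stalks of $aF$ are connected, $F\to aF$ is an equivalence on Nisnevich stalks.

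This is a local statement, so $\mathcal P\to a\mathcal P$ is an equivalence of Nisnevich sheaves. Now apply $(*)$ to $a\mathcal P$ with $U=X$. ∎

Let $V$ have rank $r$ on $X$. Put $T=X^{-V}$, and let $V^0$ be the complement of the zero section. In $SH(X)$ there is a cofibre sequence
$$\Sigma^\infty_+V^0\to\mathbf 1_X\to\Sigma^V\mathbf 1_X .$$
Its second map is the stable cohomotopy Euler class $e^s(V)\in[T,\mathbf 1]$; see [DJK].

Let $\mathcal T$ be the fibre of $\Omega^\infty\Sigma^\infty_+V^0\to\Omega^\infty\mathbf 1_X$ over $1$. Thus $\mathcal T(X)$ is the space of nullhomotopies of $e^s(V)$. Let $\mathcal S$ be the motivic localization of $V^0$ over $X$. The unit of stabilization gives a map $\mathcal S\to\mathcal T$.

**Proposition 3.3.** *Suppose $r\ge3$ and $d\le2r$. Then every element of $\pi_0\mathcal T(X)$ comes from a nowhere vanishing section of $V$. In particular, such a section exists if and only if $e^s(V)=0$.*

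*Proof.* Put $S=\mathbb A^r\setminus0\simeq S^{2r-1,r}$ and $F=\operatorname{fib}(S\to QS)$. By (M3), $F\in O(S^{4r-3,2r})$. By (M1) and (M4), its homotopy sheaves are torsion.

Given $\sigma\in\mathcal T(X)$, let $\mathcal P$ be the fibre of $\mathcal S\to\mathcal T$ over $\sigma$. Where $V$ is trivial, $\mathcal S\to\mathcal T$ is the restriction of $S\to QS$. Since $QS$ is connected, $\sigma$ is locally homotopic to the base point. Hence $\mathcal P$ is locally equivalent to $F$, and Lemma 3.2 lifts $\sigma$ to $\mathcal S(X)$.

Let $P$ be the scheme of pairs $(v,\varphi)\in V\times_XV^\vee$ with $\varphi(v)=1$. It is a vector bundle torsor over $V^0$, and it equals $X\times_{BGL_r}BGL_{r-1}$. A point of $\mathcal S(X)$ therefore gives a motivic lift of $X\to BGL_r$ to $BGL_{r-1}$. By (M5), $V\cong V'\oplus\mathcal O$. Then $P=GL(V)/GL(V')$, and the second part of (M5) represents the lift of $\sigma$ by an actual section. ∎

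Put $L=\det V$. Truncation maps $\mathbf 1\to H\mathbb Z$ to $H\mathbf K^{MW}_*\to H\mathbf K^M_*$. On fibres this gives a map $f_1\mathbf 1\to H\mathbf I^{*+1}$, which is surjective on zeroth homotopy modules. We obtain a commutative diagram with exact rows:
$$\begin{array}{ccccccc}
[T,\Sigma^{-1}H\mathbb Z]&\xrightarrow{\partial}&[T,f_1\mathbf 1]&\to&[T,\mathbf 1]&\to&[T,H\mathbb Z]\\
\downarrow\cong&&\downarrow\phi&&\downarrow&&\downarrow\cong\\
H^{r-1}(X,\mathbf K^M_r)&\to&H^r(X,\mathbf I^{r+1}(L))&\to&\widetilde{CH}{}^r(X,L)&\to&CH^r(X).
\end{array}\tag{3.1}$$
The class $e^s(V)$ maps to $e(V)$, since both are pullbacks of the Thom class along the zero section.

**Lemma 3.4.** *Let $r\ge\max(3,d-2)$. The composite of $\phi$ with reduction to*
$$H^r(X,\mathbf K^M_{r+1}/2)=H^{2r+1,r+1}(X,\mathbb Z/2)=[T,s_1\mathbf 1]$$
*is the map induced by $f_1\mathbf 1\to s_1\mathbf 1$, and it is injective. If also $r\ge d-1$, then $[T,f_1\mathbf 1]=0$.*

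*Proof.* The spectrum $B=H(\mathbf K^M_{*+1}/2)$ has $f_2B=0$, because Milnor K-theory vanishes in negative degrees. Hence $f_1\mathbf 1\to B$ factors through $s_1\mathbf 1=\Sigma^{1,1}H\mathbb Z/2$.

The resulting map $s_1\mathbf 1\to B$ is determined by its effect on zeroth homotopy modules. This is a surjective endomorphism of $\mathbf K^M_{*+1}/2$. That homotopy module is generated by $1\in K^M_0/2$, so the endomorphism is the identity. This proves the first assertion.

The spectrum $\mathrm{Re}\,T$ has cells only in dimensions at most $d-2r<0$. By Lemma 3.1 and (M2), $[T,f_q\mathbf 1]=0$ whenever $q\ge\max(1,d-r)$. Taking $q=2$ gives injectivity. Taking $q=1$ gives the last assertion. ∎

**Proof of Theorem D.** By Lemma 3.4, $\phi$ is injective. The four lemma applied to (3.1) shows that $[T,\mathbf 1]\to\widetilde{CH}{}^r(X,L)$ is injective. So $e(V)=0$ implies $e^s(V)=0$. Since $r=d-2\ge3$ and $d\le2r$, Proposition 3.3 gives a section. The converse is clear. ∎

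We also need to know which invariants of sections occur. Suppose $V=V'\oplus\mathcal O$, with its section $s_0=(0,1)$. Let $\bar u\in H^{2r-1,r}(V^0,\mathbb Z)$ be the unique class whose boundary is the Thom class and which satisfies $s_0^*\bar u=0$.

**Corollary 3.5.** *Let $r\ge\max(3,d-2)$ and $w\in H^{2r-1,r}(X,\mathbb Z)$. Suppose that $r\ge d-1$, or that $w$ lifts to $H^{r-1}(X,\mathbf K^{MW}_r(L))$. Then $w=s^*\bar u$ for a nowhere vanishing section $s$ of $V$.*

*Proof.* The section $s_0$ identifies $\pi_0\mathcal T(X)$ with $[T,\Sigma^{-1}\mathbf 1]$. The image of a section $s$ in $[T,\Sigma^{-1}H\mathbb Z]$ is $s^*\bar u$, up to a fixed sign. Under either hypothesis, Lemma 3.4 and (3.1) give $\partial w=0$. So $w$ lifts to $[T,\Sigma^{-1}\mathbf 1]$, and Proposition 3.3 applies. ∎

## 4. Ranks at least $d-3$

### The classes $\tilde c_n$

Let $n$ be odd, let $k\ge1$, and let $W$ have rank $n+k-1$ and determinant $L$. In the total space of $\operatorname{Hom}(\mathcal O^k,W)$, the locus $D$ of non-injective maps has codimension $n$. The maps with kernel of dimension at least two have codimension $2n+2$. They can therefore be ignored in sheaf cohomology of degree at most $n$.

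On the rest of $D$, the kernel $\kappa$ and cokernel $\gamma$ are bundles of ranks $1$ and $n$. The normal bundle is $\operatorname{Hom}(\kappa,\gamma)$, with determinant $L\otimes\kappa^{1-n}$. This is $L$ times a square, so $D$ has a fundamental class
$$[D]\in H^n_D(\operatorname{Hom}(\mathcal O^k,W),\mathbf K^{MW}_n(L)).$$
Forgetting supports and using homotopy invariance defines $\tilde c_n(W)\in\widetilde{CH}{}^n(X,L)$.

This class commutes with pullback. It equals $e(W)$ when $k=1$, and it vanishes when $W$ has $k$ everywhere independent sections. The map $f\mapsto f\oplus1$ is transverse to the degeneracy locus and preserves $\kappa$ and $\gamma$, so $\tilde c_n(W\oplus\mathcal O)=\tilde c_n(W)$. Thus $\tilde c_n$ is defined on $K_0$ of any smooth affine variety.

### Proof of Theorem C

The conditions are necessary: take $\xi=[V]$. In all four cases $2r\ge d$. It therefore suffices to find an algebraic bundle of rank $r$ with the same topological K-class as $\xi$.

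**(a)** For $r\ge d$, use Serre's theorem. For $r=d-1$, add an element of $F^dK_0(X)$ to kill $c_d$, and apply [Mu].

**(b)** This is Lemma 2.1.

**(c)** Lemma 2.1 gives $\zeta$ and a bundle $V$ of rank $d-2$. The class $\zeta$ vanishes off a closed set of codimension at least $d-1$. By (2.1),
$$e(V)=\tilde c_{d-2}(\xi+\zeta)=\tilde c_{d-2}(\xi)=0 .$$
Now apply Theorem D.

**(d)** Put $n=d-2$, which is even. By Lemma 2.1, $\xi$ is stably represented by a bundle $V$ of rank $n$. Put $L=\det V$, $T=X^{-V}$ and $W=V\oplus\mathcal O$. We will find a nowhere vanishing section $s$ of $W$ with $e(W/s)=0$. Theorem D then finishes the proof.

*Step 1: use the cobordism hypothesis.* The class $e^s(V)$ dies in $[T,MGL]$, so it lifts to $C=\operatorname{fib}(\mathbf 1\to MGL)$. By the Schubert cell structure of $MGL$, the spectrum $C$ is built from one cell $S^{1,1}$ and cells of weight at least two. Hence $C\to\mathbf 1$ factors through $f_1\mathbf 1$, and $s_1C=\Sigma^{1,1}H\mathbb Z$. Also $[H\mathbb Z,H\mathbb Z/2]=\mathbb Z/2$, generated by reduction.

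It follows that $e^s(V)$ has a lift $y\in[T,f_1\mathbf 1]$ whose image in $[T,s_1\mathbf 1]$ is the reduction of some $w\in H^{2n+1,n+1}(X,\mathbb Z)$. Since $W$ has rank $d-1$, Corollary 3.5 gives a nowhere vanishing section $s$ of $W$ with $s^*\bar u=w$.

*Step 2: compute $e(W/s)$.* Write points of $W^0$ as $(v,t)$, and let $\pi:W^0\to X$ be the projection. Let $R=\pi^*W/\langle(v,t)\rangle$ be the tautological quotient. The image of $(0,1)$ is a section of $R$ which vanishes transversally along $Z=\{v=0\}\cong X\times\mathbb G_m$.

Where $t\ne0$, the map $\pi^*V\to R$ is an isomorphism carrying $-v/t$ to this section. Its determinant is $\pm t$ relative to the canonical identification $\det R=\pi^*L$. Let $\theta\in H^n_Z(W^0,\mathbf K^{MW}_n(L))$ be the pullback of the Thom class of $V$. Since $n$ is even,
$$e(R)=\langle t^{n+1}\rangle\theta=\langle t\rangle\theta=\pi^*e(V)+\eta u,\qquad u:=[t]\theta\in H^n(W^0,\mathbf K^{MW}_{n+1}(L)).$$
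Here supports are forgotten after forming the products.

Modulo $\eta$, the class $u$ is $\pm\bar u$. Indeed, its residue along the zero section is the Thom class up to sign, and $s_0^*u=0$ because $[1]=0$. Pulling back along $s$ gives
$$e(W/s)=e(V)+\eta\,s^*u .$$

*Step 3: conclude.* Thus $e(W/s)$ is the image of
$$\phi(y)+\eta\,s^*u\in H^n(X,\mathbf I^{n+1}(L)).$$
By Lemma 3.4, this class reduces to $w+w=0$ in $H^n(X,\mathbf K^M_{n+1}/2)$. It therefore comes from $H^{d-2}(X,\mathbf I^d(L))$.

This last group is zero. Indeed $\mathbf I^{d+1}=0$ on $X$ [AF, Proposition 5.1], so the Milnor conjectures give $\mathbf I^d(L)=\mathcal H^d(\mathbb Z/2)$. The Bloch–Ogus terms $H^p(X,\mathcal H^q)$ vanish for $p>q$ and for $q>d$. Hence $H^{d-2}(X,\mathcal H^d)$ is a subquotient of $H^{2d-2}(X(\mathbb C),\mathbb Z/2)=0$. ∎

## 5. Rank two

Call a bundle with a nondegenerate alternating $L$-valued form *$L$-symplectic*. A rank two bundle with determinant $L$ is $L$-symplectic. Let $\mathbf h(P)=P\oplus(P^\vee\otimes L)$ be the hyperbolic bundle, and put $H=\mathbf h(\mathcal O)$.

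A nowhere vanishing section $v$ of an $L$-symplectic bundle $M$ gives a splitting $M\cong(v^\perp/v)\perp H$. This holds on affine schemes and also topologically. Every $M$ on $X$ is an orthogonal summand of some $H^k$, because $M\perp(-M)\cong\mathbf h(M)$. So each rank two class in $KSp(X,L)$ has the form
$$\xi=[M]-(m-1)[H],\qquad\operatorname{rk}M=2m,$$
with $M$ unique up to adding copies of $H$.

Suppose $d\le6$. A complex bundle of rank at least four on $X(\mathbb C)$ has a nowhere vanishing continuous section, unique up to homotopy. Hence $M^{an}\cong E\perp H^{m-1}$ for a rank two bundle $E$, unique up to isomorphism. This defines $\rho(\xi)=E$.

For an algebraic rank two bundle $V$ we have $\rho([V])=V^{an}$. Since $\mathbf h$ commutes with realization,
$$\rho(\xi+\mathbf h\zeta)=\rho(\xi)\quad\text{for }\zeta\in F^jK_0(X),\ 2j>d.\tag{5.1}$$

### Proof of Theorem B

We first define $\tilde b_2$, a twisted form of the Borel class of Panin and Walter [PW], over any smooth base.

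If $M$ has rank four, then $\det M=L^{\otimes2}$, and we put $\tilde b_2(M)=e(M)\in\widetilde{CH}{}^4$. If $M$ has rank at least six, pullback to $M^0$ is bijective on $\widetilde{CH}{}^4$. We define $\tilde b_2(M)$ recursively as the class which pulls back to $\tilde b_2(v^\perp/v)$, where $v$ is the tautological section.

This construction is natural. Pulling back along the evident section shows that $\tilde b_2(M\perp H)=\tilde b_2(M)$. Thus $\tilde b_2$ is defined on $KSp(X,L)$. It vanishes on the class of a rank two bundle $V$, because $V\perp H$ has a nowhere vanishing section. This proves necessity.

Conversely, suppose $\tilde b_2(\xi)=0$. By Serre's theorem, $\xi=[M]-2[H]$ with $M$ of rank six. For $\zeta\in F^6K_0(X)$, the underlying K-class of $\mathbf h\zeta$ is $2\zeta$. Since $CH^6(X)$ is divisible, adding a suitable $\mathbf h\zeta$ to $\xi$ lets us assume that $c_6(M)=0$. This preserves $\rho(\xi)$ by (5.1). It preserves $\tilde b_2(\xi)$ by (2.1), since $\zeta$ vanishes off a finite set.

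Murthy's theorem now gives $M\cong M'\perp H$, and $e(M')=\tilde b_2(\xi)=0$. Theorem D gives $M'\cong V\perp H$. Therefore $\rho(\xi)=V^{an}$. ∎

### Fivefolds

**Lemma 5.1.** *Let $d=5$. There is a surjection $\varepsilon$ from the rank two classes in $KSp(X,L)$ onto $\widetilde{CH}{}^2(X,L)$ such that $\varepsilon(\xi)$ lifts $c_2(\xi)$. If $\varepsilon(\xi)=\varepsilon(\xi')$, then $\xi-\xi'\in\mathbf h(F^3K_0(X))$.*

*Proof.* Use the Gersten spectral sequence for $KSp(X,L)=GW^2_0(X,L)$; see [FS] and [AF, §4]. Suppressing twists, the codimension $p$ term contributing to this group is
$$\bigoplus_{x\in X^{(p)}}GW^{2-p}_0(\mathbb C(x)).$$
The codimension $p$ term receiving differentials from this total degree is $\bigoplus_{x\in X^{(p)}}W^{3-p}(\mathbb C(x))$. For a field, $GW^2_0$ is detected by rank, $GW^1_0=0$, $GW^2_1=KSp_1=0$, and $W^i=0$ unless $4\mid i$.

Hence the rank zero classes form the step $F^2$ of the codimension filtration. The $E_2$-term in codimension two is $\widetilde{CH}{}^2(X,L)$ [FS]. It receives no higher differential, since $KSp_1=0$ for fields. It supports none, since $W^{-1}=W^{-2}=0$ for fields. So $F^2/F^3=\widetilde{CH}{}^2(X,L)$.

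Let $\varepsilon(\xi)$ be the class of $[H]-\xi$. The forgetful map to K-theory shows that it lifts $-c_2([H]-\xi)=c_2(\xi)$.

For $p=3,4,5$, the hyperbolic map $K_0(\mathbb C(x))\to GW^{2-p}_0(\mathbb C(x))$ has cokernel $W^{2-p}(\mathbb C(x))=0$. Descending induction on $p$ gives $F^3=\mathbf h(F^3K_0(X))$. ∎

For $\zeta\in F^3K_0(X)$, the underlying class $\zeta+\zeta^\vee\otimes L$ of $\mathbf h\zeta$ lies in $F^4K_0(X)$, because duality acts by $-1$ on $F^3K_0/F^4K_0$. Adding it changes $c_4$ by an element of $6\,CH^4(X)$. Together with (5.1), this shows that
$$\rho_L(z)=\rho(\xi),\qquad\Phi_L(z)=c_4(\xi)\bmod6$$
are independent of the choice of $\xi\in\varepsilon^{-1}(z)$.

### Proof of Theorem A

An algebraic rank two bundle $V$ gives $z=\varepsilon([V])$, with $\Phi_L(z)=0$ and $\rho_L(z)=V^{an}$. This proves necessity in (1) and (2).

Now let $z=\varepsilon(\xi)$ be arbitrary. By Serre's theorem, $\xi=[M]-[H]$ with $M$ of rank four. A general section $v$ of $M$ is nowhere zero on an open set $U$ whose complement has codimension at least four. Put $N=v^\perp/v$, a rank two bundle on $U$. Then $\xi|_U=[N]$ in $K_0(U)$, so $c_3(\xi)=0$. The splitting principle gives
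$$P^1c_2\equiv c_1^2c_2-2c_2^2-c_1c_3+4c_4\pmod3,$$
and (3) follows.

Assume $\Phi_L(z)=0$. We construct a rank two bundle with Chern classes $c_1(L)$ and $c_2(\xi)$ and with topological type $\rho(\xi)$. This proves sufficiency in both (1) and (2).

*Step 1: realize the Chern classes.* By Lemma 2.1, there are $\zeta\in F^4K_0(X)$ and a rank three bundle $V$ with $[V]=\xi+\zeta+1$ in $K_0(X)$. Shrink $U$, keeping its complement of codimension at least four, so that $\zeta|_U=0$. Choose a Jouanolou torsor $J\to U$. For some $k\ge1$ there is an isomorphism
$$W|_J\cong N|_J\oplus\mathcal O^k,\qquad W:=V\oplus\mathcal O^{k-1}.\tag{5.2}$$

Hence $e(V)=\tilde c_3(W)$ vanishes on $J$, and so on $X$ by (2.1). Theorem D gives $V=V'\oplus\mathcal O$. For every nowhere vanishing section $s$ of $V$, the quotient $V/s$ has the required Chern classes. It remains to choose $s$ so that $V/s$ has the right topological type.

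*Step 2: choose the section.* Let $Y=\operatorname{Hom}(\mathcal O^k,W)\setminus D$, as in §4 with $n=3$. The decomposition $W=V'\oplus\mathcal O^k$ gives a section $s_0$ of $Y$. Since $\tilde c_3(W)=0$, the localization sequence gives a class
$$u\in H^2(Y,\mathbf K^{MW}_3(L))$$
with boundary $[D]$, which we normalize by $s_0^*u=0$. Let $\bar u\in H^{5,3}(Y,\mathbb Z)$ be its image. Under the embedding $V^0\to Y$, $f\mapsto f\oplus1$, the class $\bar u$ restricts to the class of Corollary 3.5.

The isomorphism (5.2) defines an $X$-morphism $s_N:J\to Y$ with cokernel $N|_J$. By (2.1), $s_N^*u$ is pulled back from $H^2(X,\mathbf K^{MW}_3(L))$. Corollary 3.5 therefore gives a nowhere vanishing section $s$ of $V$ with
$$\big((s\oplus1)^*\bar u\big)|_J=s_N^*\bar u.\tag{5.3}$$

*Step 3: identify the topological type.* The map $J(\mathbb C)\to X(\mathbb C)$ is $7$-connected. Choose a complex $P$ of dimension at most five and a map $g:P\to J(\mathbb C)$ whose composite to $X(\mathbb C)$ is a homotopy equivalence. By the definition of $\rho$, we have $g^*N\cong g^*\rho(\xi)$.

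The fibre of $Y(\mathbb C)\to X(\mathbb C)$ is homotopy equivalent to $U(k+2)/U(2)$. It is $4$-connected, with $\pi_5=\mathbb Z$. The Betti class of $\bar u$ restricts to a generator of its $H^5$, since its boundary is the class of the irreducible degeneracy locus.

By obstruction theory, two sections over $P$ are therefore homotopic exactly when they give the same pullback of this class. By (5.3), $s\oplus1$ and $s_N$ are homotopic over $P$, so their cokernels there are isomorphic. Hence $(V/s)^{an}\cong\rho(\xi)$. ∎

## 6. Examples

The first lemma is Kollár's degeneration argument [Ko].

**Lemma 6.1.** *For $d\ge4$ there is a smooth hypersurface $Z\subset\mathbb P^d$, of degree divisible by $24$, on which every curve has degree divisible by $24$.*

*Proof.* Put $k=24\cdot d!$, and let $f:\mathbb P^{d-1}\to\mathbb P^d$ be the finite map given by general forms of degree $k$. Such forms separate any $d+1$ points. So for $2\le j\le d+1$, the $j$-tuples of distinct points with a common image form a set of dimension at most
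$$j(d-1)-(j-1)d=d-j .$$
Thus $f$ is birational onto a hypersurface $Z_0$ of degree $k^{d-1}$, and its fibres have at most $d$ points.

Let $C\subset Z_0$ be an integral curve. An integral curve $C'$ above it maps to it with degree $e\le d$, and $e\deg C=k\deg C'$. Hence $24\mid\deg C$.

The hypersurfaces containing an effective $1$-cycle of a given degree form a closed set, since Chow varieties are proper. For degrees not divisible by $24$, this set omits $Z_0$. A very general hypersurface of degree $k^{d-1}$ therefore works. ∎

Let $Z=\{G=0\}$ have degree $\delta$, and put $X=\mathbb P^d\setminus Z$. We use three facts.

- Degree defines a homomorphism $CH^{d-1}(X)\to\mathbb Z/24$ sending $h^{d-1}$ to $1$.
- Every class in $K_0(X)$ has the form $\sum_jn_j[\mathcal O(j)]$.
- $X(\mathbb C)$ is the quotient of the $(d-1)$-connected Milnor fibre $\{G=1\}$ by the free action of $\mu_\delta$.

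### Proof of Theorem E(1)

Take $d=5$ and $L=\mathcal O$, and put
$$\xi_b=[H]-b\big([\mathbf h\mathcal O(1)]-[H]\big),\qquad E_b=\rho(\xi_b).$$
Then $c(\xi_b)=(1-h^2)^{-b}$. So $c_1=0$, $c_2=bh^2$ and $Sq^2c_2=0$, while
$$\Phi_{\mathcal O}(\varepsilon\xi_b)=\tfrac{b(b+1)}2\,h^4 .$$
By Theorem A, $E_b$ is algebraizable if $12\mid b(b+1)$.

For the converse we must treat all possible algebraic lifts. Let $V$ be any algebraic bundle of rank at most three with topological Chern classes $c_1=0$ and $c_2=bh^2$. Write $[V]=\sum n_j[\mathcal O(j)]$, and let $a_ih^i$ be the Chern classes of this sum on $\mathbb P^5$.

For $i=1,2$, the group $H^{2i}(X(\mathbb C),\mathbb Z)$ is $\mathbb Z/\delta$, generated by $h^i$. So $a_1\equiv0$ and $a_2\equiv b$ modulo $24$. The degree homomorphism gives $a_4\equiv0\pmod{24}$.

Put $p_i=\sum n_jj^i$. Since $24\mid j(j-1)(j-2)(j-3)$, Newton's identities give Schwarzenberger's congruence
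$$0\equiv p_4-6p_3+11p_2-6p_1\equiv2b(b+1)-18a_3\pmod{24}.\tag{6.1}$$
If $V$ has rank two, then $a_3h^4=0$ in $CH^4(X)$. So $24\mid a_3$, and $12\mid b(b+1)$. ∎

The obstruction for $E_2$ has order two, and that for $E_4$ has order three. Both primary parts of $\Phi$ are therefore needed.

### Proof of Theorem E(2)

For $d=5$, take $E=E_1\oplus\mathbb C$. It is not algebraizable, by (6.1) modulo $3$. The bundle $E\oplus\mathbb C$ is algebraizable by Theorem C(a).

Now let $d\ge4$ with $d\ne5$, so that $q:=2^{\lfloor d/2\rfloor}\ge d$. Since $2(d-1)>d$, there is a topological splitting $\mathcal O(1)^{\oplus(d-1)}\cong E\oplus\mathbb C$.

The connectivity of the Milnor fibre gives a $\{\pm1\}$-equivariant map $S^d\to\{G=1\}$, and hence a map $\mathbb{RP}^d\to X(\mathbb C)$. It pulls $\mathcal O(1)$ back to the complexified tautological line bundle $\lambda$. We have $\lambda^2=1$, and $\lambda-1$ has order $q$ in K-theory [Ad].

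Let $\xi=\sum n_j[\mathcal O(j)]$ be any lift of $E$, and put $m=\sum_{j\text{ odd}}n_j$. Pulling back to $\mathbb{RP}^d$ gives $m\equiv d-1\pmod q$. Therefore
$$c(\xi)\equiv(1+h)^m\equiv(1+h)^{d-1}\pmod{(2,h^d)}.$$
So $c_{d-1}(\xi)$ has odd degree, and $\xi$ is not the class of a bundle of rank $d-2$. ∎

### Proof of Theorem E(3)

The case $r=1$ is clear. If $d\le5$, topological K-classes of given rank are determined by $c_1$ and $c_2$, and every pair in $CH^1(X)\times CH^2(X)$ comes from $K_0(X)$. So a bundle with algebraic Chern classes has a lift, and Theorem C(a) applies when $r\ge d-1$.

For the negative cases, products with affine spaces reduce us to $(r,d)=(2,4)$, $(3,5)$, and $(r,6)$ with $r\ge4$. Part (2) covers the first two.

For the last, let $U$ be the complement of a smooth conic in $\mathbb P^2$, and put $X=\mathbb G_m^4\times U$. Then $X(\mathbb C)\simeq(S^1)^4\times\mathbb{RP}^2$. Pull back a generator of $\widetilde K(S^6)$ along the collapse onto the top cell. The result is the nonzero element of the direct summand $\widetilde K(S^4\wedge\mathbb{RP}^2)=\mathbb Z/2$.

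All Chern classes of this element vanish, because $c_3$ of the generator is even and $H^6(X(\mathbb C),\mathbb Z)=\mathbb Z/2$. It restricts to zero on $\{1\}\times U$, whereas $K_0(X)=K_0(U)$. So it is not algebraic. For each $r\ge3$ it is the reduced class of a rank $r$ bundle, which is the required example. ∎
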